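\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Rigidity of symmetric spaces of non--compact type]{Ricci and scalar curvature rigidity of manifolds which are asymptotic to a symmetric space of non--compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

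\begin{abstract}
Let $X$ be a symmetric space of non--compact type with its Einstein metric. With at most finitely many exceptions for $X$, we prove that a complete manifold which has an end strongly asymptotic to $X$, and whose Ricci curvature is at least that of $X$, is isometric to $X$. The rank is arbitrary, and no spin, almost complex or topological assumption is made. For manifolds of bounded Ricci curvature it suffices, in large dimensions, to assume a scalar curvature bound with a correction term. This term cannot be omitted unless $X$ is real hyperbolic. The proof uses harmonic maps into a cone over $X$.
\end{abstract}
\maketitle

\section{Introduction}
By a theorem of M.~Min-Oo, a strongly asymptotically hyperbolic spin manifold with $\scal \geq -n(n-1)$ is the real hyperbolic space (cf.~\cite{MinO,AnDa}). One would like to have such a theorem for the other symmetric spaces of non--compact type (cf.~\cite{MinO2}). For $\C \mathrm{H}^m$ the known versions require the competitor to carry part of the structure of the model. It is K\"ahler in the work of M.~Herzlich \cite{He} and of H.~Boualem and M.~Herzlich \cite{BoHe}. In the work of M.~Listing \cite{List1,List2} it is almost Hermitian, and derivatives of the almost complex structure enter the scalar curvature bound.

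Much less is known in purely Riemannian terms. The real hyperbolic space is rigid under a lower Ricci bound without the spin assumption (cf.~\cite{ShTi,BMQ}). Y.~Rollin \cite{Ro} proved by Seiberg--Witten theory that an Einstein metric on the $4$--ball which is asymptotic to $\C \mathrm{H}^2$ is complex hyperbolic. Rigidity theorems for general symmetric spaces use sectional curvature (cf.~\cite{SZ}), while the results in \cite{Biq,Bam,DaKr,CSY} concern metrics which are globally close to the model. Here we prove a global theorem for all symmetric spaces of non--compact type and large dimension.

Throughout, $(X,g_0)$ is a symmetric space of non--compact type and dimension $n$, possibly reducible, whose factors are scaled so that $\Ric =-g_0$. We write $r$ for the distance to a point $o\in X$ and $Q:=\lim _{R\to \infty }R^{-1}\log \mathrm{vol}\,B_R(o)$ for the volume entropy. The Hilbert--Schmidt norm of a tensor is $|\cdot |$, and $\| \cdot \| $ is the operator norm.

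\begin{defn}
A connected Riemannian manifold $(M^n,g)$ has an end \emph{strongly asymptotic to} $X$ if a closed domain $E\subset M$ with smooth boundary can be identified diffeomorphically with $\{ r\geq R_0\} \subset X$ in such a way that
\[
|g-g_0|+|\nabla ^0(g-g_0)|+|\nabla ^0\nabla ^0(g-g_0)|\in O(e^{-(Q-1)r}),
\]
where $\nabla ^0$ is the Levi--Civita connection of $g_0$. Nothing is assumed about $M-E$. In particular, $M$ may have other ends.
\end{defn}
For $\C \mathrm{H}^m$ rescaled to holomorphic sectional curvature $-4$, this is decay of order $2m-\sqrt{2m+2}$ in $C^2$. The assumption in \cite{List2} is decay of order greater than $2m+2$ in $C^1$.

\begin{thm}
\label{main}
For every $L\geq 0$ there are constants $c=c(L)$ and $n_0=n_0(L)$ with the following property. Let $X$ have dimension $n\geq n_0$, and let $(M,g)$ be a complete manifold with an end strongly asymptotic to $X$. Suppose that at each point of $M$ there is a symmetric $2$--tensor $P$ with
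\begin{equation}
\label{hyp}
\Ric \geq -g+P,\qquad \| P\| \leq L,\qquad \tr P\geq \frac{c}{\sqrt{n}}\,|P| .
\end{equation}
Then $(M,g)$ is isometric to $X$.
\end{thm}

There are only finitely many spaces $X$ in each dimension, so the choice $P=0$ gives:

\begin{cor}
\label{cor_ric}
For all but finitely many symmetric spaces $X$ of non--compact type, every complete manifold with $\Ric \geq -g$ and an end strongly asymptotic to $X$ is isometric to $X$.
\end{cor}
Thus $X$ is the only complete Einstein manifold with its asymptotics. Moreover, no change of metric or topology on a compact part of $X$, however large, preserves the lower Ricci bound. To our knowledge no statement of this kind was known in higher rank.

The choice $P=\Ric +g$ gives a scalar curvature statement. Let $\Ric _0$ be the trace free Ricci tensor. If $\tr P\geq 0$, then $|P|\leq |\Ric _0|+\tr P/\sqrt{n}$. With $c':=2c(L+1)$ and $n\geq c'$ we therefore obtain:

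\begin{cor}
\label{cor_scal}
For every $L$ there are $c'$ and $n_0'$ with the following property. If $n\geq n_0'$, and $(M,g)$ is complete, has an end strongly asymptotic to $X$, and satisfies $\| \Ric \| \leq L$ as well as
\[
\scal \geq -n+\frac{c'}{\sqrt{n}}\,|\Ric _0| ,
\]
then $(M,g)$ is isometric to $X$.
\end{cor}
This is a Riemannian counterpart of the inequalities in \cite{List1,List2}. A theorem of J.~Corvino \cite{Co} shows at once that some correction term is necessary.

\begin{prop}
\label{flex}
If $X$ is not a real hyperbolic space, there are metrics on $X$, arbitrarily $C^2$--close to $g_0$ and equal to $g_0$ outside a ball, with $\scal \geq -n$ and $\scal \not\equiv -n$.
\end{prop}

Our argument gives a very large $n_0$, which we have not computed. It does not decide corollary \ref{cor_ric} for the remaining finitely many spaces, nor whether the Ricci bound in corollary \ref{cor_scal} can be dropped.

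We use the non--compact Bochner technique with a harmonic map in the place of a harmonic spinor. This is close in spirit to R.~Bartnik's use of harmonic coordinates when $\Ric \geq 0$ (cf.~\cite{Bar}). For a map $u:M\to X$ we find a Bochner--Weitzenb\"ock formula whose error is quadratic in $u^*g_0-g$, with constants independent of $n$. A Hardy inequality with constant of order $n$ absorbs this error as long as $\dd u$ is bounded, but there is no a priori bound on $\dd u$. Therefore we map $M$ into a cone over $X$. The square of the radial coordinate is strictly convex there, and it supplies both the Hardy inequality and the control of large gradients. Harmonic maps into cones are familiar from the theory of liquid crystals (cf.~\cite{Lin}). We also borrow the stress--energy tensor from \cite{BaEe}, and the description of boundary terms by the Einstein tensor from \cite{He2}.

\section{Preliminaries}
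We use $\Delta =\tr \nabla ^2$ and identify symmetric $2$--tensors with endomorphisms. The letter $C$ denotes absolute constants. In particular, they do not depend on $n$, $X$ or $L$. Constants written $C'$ or hidden in $O(\cdot )$ may depend on all the data.

Let $R$ be the curvature tensor of $X$, with the sign for which $\ip{R(x,y)y,x}\leq 0$. For a symmetric endomorphism $k$ of $TX$ define
\[
\cK (k)y:=\sum _\alpha R(k\epsilon _\alpha ,y)\epsilon _\alpha ,
\]
where $\epsilon _\alpha $ is an orthonormal base. The operator $\cK $ is parallel and selfadjoint, and $\cK (\Id )=\Id $. Commuting derivatives gives, for every function $f$ on $X$,
\begin{equation}
\label{commute}
\Delta \nabla ^2f=\nabla ^2\Delta f-2\nabla ^2f+2\cK (\nabla ^2f),\qquad \dv \nabla ^2f=\nabla \Delta f-\nabla f .
\end{equation}

We recall some standard facts (cf.~\cite{Eb}). A Busemann function on $X$ is smooth, its gradient $x$ is a unit vector field invariant under a transitive group of isometries, and its Hessian is $\sqrt{\cK (x\otimes x)}$. The maximum of $\tr \sqrt{\cK (x\otimes x)}$ over all unit vectors is $Q$. It is attained in the direction of the sum of the positive roots. We fix a Busemann function $t$ of this type with $t(o)=0$, and set $\xi :=\nabla t$, $H:=\nabla ^2t$. Thus
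\[
|t|\leq r,\qquad |\xi |=1,\qquad H\geq 0,\qquad \tr H=Q,\qquad |H|=1 .
\]

\begin{lem}
\label{lem_X}
We have $|\cK (k)|\leq |k|$, $\ \frac{n}{4}\leq Q^2\leq n$, $\ |\nabla H|\leq 2$ and $|\nabla ^2H|\leq Cn^{1/4}$.
\end{lem}
\begin{proof}
In an eigenbase of $k$ we have $\ip{\cK k,k}=\sum _{\alpha \neq \gamma }|K_{\alpha \gamma }|k_\alpha k_\gamma $, where $K_{\alpha \gamma }$ are the sectional curvatures. The symmetric matrix $(|K_{\alpha \gamma }|)$ has row sums $1$, which proves the first claim.

Let $\mathfrak{g}=\mathfrak{k}\oplus \mathfrak{p}$ be the Cartan decomposition. The metric on $\mathfrak{p}$ is half the Killing form, and we give $\mathfrak{k}$ minus half the Killing form. The curvature operator is $-\pi ^*\pi $, where $\pi :\Lambda ^2\mathfrak{p}\to \mathfrak{k}$ is the bracket, and $|\pi ^*z|^2=-\frac{1}{2}\tr _\mathfrak{p}(\mathrm{ad}_z^2)\leq |z|^2$. Hence $\pi ^*\pi $ has eigenvalues in $[0,1]$. Its trace is $n/2$, so $|R|^2=4\tr (\pi ^*\pi )^2\leq 2n$. The average of $|\cK (x\otimes x)|^2$ over the unit sphere is
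\[
\frac{|\Ric |^2+\frac{3}{2}|R|^2}{n(n+2)}\leq \frac{4}{n}.
\]
For some unit vector $x$, the eigenvalues $y_\alpha $ of $\sqrt{\cK (x\otimes x)}$ therefore satisfy $\sum y_\alpha ^2=1$ and $\sum y_\alpha ^4\leq 4/n$. H\"older's inequality yields $Q^2\geq (\sum y_\alpha )^2\geq n/4$. The upper bound is $Q^2\leq n|H|^2$.

By (\ref{commute}), $\Delta H=2\cK H-2H$. The functions $|H|$ and $|\nabla H|$ are constant. Hence $|\nabla H|^2=-\ip{\Delta H,H}\leq 4$, and since $\nabla R=0$,
\[
|\nabla ^2H|^2=-\ip{\Delta \nabla H,\nabla H}\leq |\nabla \Delta H||\nabla H|+C(1+|R|)|\nabla H|^2\leq C\sqrt{n}.\qedhere
\]
\end{proof}

Let $\delta \in (0,\frac{1}{10}]$. It will be fixed as an absolute constant in proposition \ref{positive}, and until then the constants $C$ do not depend on it. Set
\[
\kappa :=\frac{\delta ^2}{Q},\qquad \mu :=2\kappa (Q+2\kappa ),\qquad \nu :=1-\frac{\mu }{2},
\]
\[
b:=\frac{2\kappa }{Q+2\kappa },\qquad a:=\sqrt{\frac{\kappa (Q+\kappa )}{n-b}},\qquad \beta :=\frac{\kappa }{a}.
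\]
Lemma \ref{lem_X} gives
\begin{equation}
\label{sizes}
\kappa \leq \frac{2\delta ^2}{\sqrt{n}},\quad 0<\nu <1,\quad b\leq \frac{8\delta ^2}{n},\quad \delta ^2\leq a^2n\leq 2\delta ^2,\quad \beta \leq 2\delta .
\end{equation}
The function $V:=e^{2\kappa t}$ satisfies $\Delta V=\mu V$. Define
\[
Y:=\frac{2}{\mu }\nabla V=\frac{2V}{Q+2\kappa }\,\xi ,\qquad S:=\frac{1}{2}(\dv Y)g_0-\nabla Y=Vg_0-\frac{2}{\mu }\nabla ^2V .
\]

\begin{lem}
\label{lem_S}
We have $\cK S-\frac{1}{2}\Delta S=\nu S$ and $\dv S=\nu Y$. Moreover,
\[
|Y|+|\nabla Y|+|S-Vg_0|\leq \frac{CV}{\sqrt{n}},\qquad \| S\| +|\nabla S|+|\nabla ^2S|\leq CV .
\]
\end{lem}
\begin{proof}
The identities follow from (\ref{commute}) and $\Delta V=\mu V$. For the estimates write
\[
S=V\Big( g_0-\frac{2}{Q+2\kappa }(H+2\kappa \,\dd t^2)\Big)
\]
and use lemma \ref{lem_X}, $|g_0|=\sqrt{n}$ and $|\nabla V|+|\nabla ^2V|\leq C\kappa V\leq CV/\sqrt{n}$.
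\end{proof}

Next we describe the target of our maps. The metric $g':=g_0-b\,\dd t^2$ on $X$ is complete. It is induced on the graph of $\sqrt{b}\,t$ in the Lorentzian product $X\times \R $. Since $\frac{b}{1-b}=\frac{2\kappa }{Q}$, its connection and curvature are
\begin{equation}
\label{gprime}
\begin{split}
\nabla '_xy&=\nabla _xy-\frac{2\kappa }{Q}H(x,y)\xi ,\\
R'(x,y,y,x)&=R(x,y,y,x)-\frac{2\kappa }{Q}\big( H(x,x)H(y,y)-H(x,y)^2\big) .
\end{split}
\end{equation}
In particular, $R'(x,y,y,x)\leq R(x,y,y,x)\leq 0$. Let $\cC :=(0,\infty )\times X$ be the cone with the metric
\[
a^{-2}\dd v^2+v^2g'=e^{2as}(\dd s^2+g'),\qquad v=e^{as}.
\]
Its curvature tensor is $v^2$ times the pull back of the sum of $R'$ and the tensor of constant curvature $-a^2$ for $g'$.

For a map $u:M\to (X,g_0)$ between manifolds of dimension $n$ we write
\[
A:=\dd u\,\dd u^*,\quad k:=A-\Id ,\quad h:=u^*g_0-g,\quad B:=\nabla \dd u,\quad Z:=\tr B .
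\]
The tensors $h$ and $k$ have the same eigenvalues. Tensors on $X$ are evaluated along $u$ without further notice. For a map $U=(v,u):M\to \cC $ we also put
\[
G:=\dd s^2+u^*g',\qquad e:=\tr G,\qquad e':=\tr u^*g',
\]
so that $|\dd U|^2=v^2e$. By (\ref{gprime}), $U$ is harmonic if and only if
\begin{equation}
\label{harmonic}
\Delta v=a^2e'v,\qquad Z=\frac{2\kappa }{Q}\ip{A,H}\xi -2a\,\dd u(\nabla s).
\end{equation}
The constants $a$ and $b$ were chosen to make $(e^{\kappa t},\mathrm{id}):X\to \cC $ harmonic. Every harmonic $U$ satisfies
\begin{equation}
\label{convex}
\tfrac{1}{2}\Delta v^2=a^2|\dd U|^2,
\end{equation}
and the Bochner formula of \cite{EeSa} gives
\begin{equation}
\label{ES}
\tfrac{1}{2}\Delta |\dd U|^2\geq |\nabla \dd U|^2+v^2\Big( \ip{\Ric ,G}+\ip{\cK A,A}+a^2\big( e'^2-|u^*g'|^2\big) \Big) .
\end{equation}
The last two terms in the bracket are non--negative.

\begin{proof}[Proof of proposition \ref{flex}]
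Suppose that the equation $\nabla ^2f-(\Delta f)g_0-f\,\Ric =0$ has no non--trivial solution on a ball. Then, by \cite[Thm.~1]{Co}, every sufficiently small multiple of a smooth function with compact support in the ball equals $\scal _g-\scal _{g_0}$ for a nearby metric $g$ which agrees with $g_0$ outside the ball. This gives the required metrics.

A non--trivial solution satisfies $\nabla ^2f=\frac{f}{n-1}g_0$ and is not constant. At a point where $\nabla f\neq 0$, all planes containing $\nabla f$ then have curvature $-\frac{1}{n-1}$. Hence $X$ has rank one, and being isotropic it has constant curvature.
\end{proof}

\section{Bochner--Weitzenb\"ock formulas for maps into the cone}
We write $\cE :=\Ric +g$. The first formula holds for every metric $g$ and every map $u$.

\begin{prop}
\label{identity}
For a smooth map $u:(M^n,g)\to X$ define the vector field
\[
W_0:=\tfrac{1}{2}\ip{S,\nabla k}-\tfrac{1}{2}\ip{k,\nabla (S\circ u)}-\dd u^*(SZ)+\nu \big( h-\tfrac{1}{2}(\tr h)g\big) (\dd u^*Y).
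\]
Then
\[
\dv W_0=\ip{\cE ,u^*S}+\sum _{i,j}S(B_{ij},B_{ij})+\mathfrak{R},
\]
where $|\mathfrak{R}|\leq CV\big( |k|^2+|Z|^2+|k||B|\big) $.
\end{prop}
\begin{proof}
Let $e_i$ be an orthonormal base of $TM$ and $u_i:=\dd u(e_i)$. Then $A=\sum u_j\otimes u_j$ and
\[
(\Delta \dd u)(e_j)=\nabla _jZ+\dd u(\Ric \,e_j)+\cK (A)u_j .
\]
Since $\cK (A)A-A=\cK (k)+\cK (k)k$, we get
\[
\begin{split}
\tfrac{1}{2}\ip{S,\Delta k}=\ip{\cE ,u^*S}&+\sum S(B_{ij},B_{ij})+\sum S(\nabla _jZ,u_j)\\
&+\ip{\cK S,k}+\ip{S,\cK (k)k}.
\end{split}
\]
The chain rule gives $\Delta (S\circ u)=\Delta S+\nabla ^2_kS+\nabla _ZS$, where $\nabla ^2_k:=\sum \nabla ^2_{k\epsilon _\alpha ,\epsilon _\alpha }$. The first two terms of $W_0$ have the divergence $\frac{1}{2}\ip{S,\Delta k}-\frac{1}{2}\ip{k,\Delta (S\circ u)}$. For the third term we compute
\[
\begin{split}
\dv \dd u^*(SZ)=\sum S(\nabla _jZ,u_j)&+S(Z,Z)+\ip{\dv S,Z}\\
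&+\sum (\nabla _{k\epsilon _\alpha }S)(\epsilon _\alpha ,Z).
\end{split}
\]
The stress--energy tensor satisfies $\dv (h-\frac{1}{2}(\tr h)g)=\dd u^*Z$, and $\dd u\,h\,\dd u^*=k+k^2$. Hence the fourth term has the divergence
\[
\nu \Big( \ip{Z,AY}+\ip{k+k^2-\tfrac{1}{2}(\tr k)A,\nabla Y}+\ip{Y,{\textstyle \sum }h_{ij}B_{ij}-\tfrac{1}{2}(\tr k)Z}\Big) .
\]
The terms containing $\nabla Z$ cancel. Because $\ip{k-\frac{1}{2}(\tr k)\Id ,\nabla Y}=-\ip{k,S}$, the terms which are linear in $k$ and $Z$ add up to
\[
\ip{\cK S-\tfrac{1}{2}\Delta S-\nu S,k}+\ip{\nu Y-\dv S,Z},
\]
and this vanishes by lemma \ref{lem_S}. What remains is
\[
\begin{split}
\mathfrak{R}=&\ip{S,\cK (k)k}-\tfrac{1}{2}\ip{k,\nabla ^2_kS+\nabla _ZS}-S(Z,Z)-\sum (\nabla _{k\epsilon _\alpha }S)(\epsilon _\alpha ,Z)\\
&+\nu \Big( \ip{Z,kY}+\ip{k^2-\tfrac{1}{2}(\tr k)k,\nabla Y}+\ip{Y,{\textstyle \sum }h_{ij}B_{ij}-\tfrac{1}{2}(\tr k)Z}\Big) .
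\end{split}
\]
The estimate follows from lemmas \ref{lem_X} and \ref{lem_S}. Note that each factor $|\tr k|\leq \sqrt{n}|k|$ comes with a factor $Y$ or $\nabla Y$.
\end{proof}

From now on $(M,g)$ satisfies (\ref{hyp}). We take $c\geq 30$ larger than an absolute constant, and $n\geq c^2$ large in terms of $L$ and $\delta $.

Let $U=(v,u)$ be a harmonic map from an open subset of $M$ to $\cC $, and let $\lambda _i$ be the singular values of $\dd u$ with respect to $g_0$. Set
\[
\tau :=t\circ u,\qquad f:=s-\beta \tau ,\qquad q:=\nabla f,
\]
\[
D^2:=\sum _i(\lambda _i-1)^2+|q|^2,\qquad \cB ^2:=|B|^2+|\nabla q|^2 .
\]
Both $D$ and $\cB $ vanish for the model map. The sum $\sum (\lambda _i-1)^2$ is the squared distance from $\dd u$ to the set of linear isometries, and this set is invariant under parallel transport. Hence $D$ is locally Lipschitz, and
\begin{equation}
\label{D}
\begin{gathered}
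|\nabla D|\leq \cB \quad \text{a.e.},\qquad \| \dd u\| \leq 1+D,\\
|k|\leq D(2+D),\qquad |\nabla s|\leq 2(D+\delta ).
\end{gathered}
\end{equation}
Define the concave function
\[
\psi (D):=\min \Big\{ \frac{\delta }{16}\log \Big( 1+\frac{D}{\delta }\Big) ,\ \sqrt{L+3}\Big\} ,
\]
and let $D_*>2$ be the point at which it becomes constant. It is essential that $D_*$ does not depend on $n$. Constants which depend only on $L$ and $\delta $ are denoted by $C_*$. We will combine the three vector fields
\[
\begin{split}
W_1&:=e^{2af}W_0+v^2\big( \nabla _qq-(\dv q)q\big) ,\\
W_2&:=\tfrac{1}{2}\nabla \big( |\dd U|^2-nv^2\big) ,\\
W_3&:=a^{-2}\psi (D)^2\,v\nabla v .
\end{split}
\]
Note that $e^{2af}\,V\circ u=v^2$.

\begin{lem}
\label{near}
On $\{ D\leq 2\} $ we have
\[
v^{-2}\dv W_1\geq \tfrac{1}{2}\cB ^2-C\Big( 1+\frac{Ln}{c}\Big) D^2
\]
and
\[
v^{-2}|W_1-W_2|\leq C\Big( \delta +\frac{1}{\sqrt{n}}\Big) \cB +C .
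\]
\end{lem}
\begin{proof}
Insert $\nabla s=q+\beta \,\dd u^*\xi $ into (\ref{harmonic}). This gives
\[
\begin{split}
Z&=\frac{2\kappa }{Q}\ip{k,H}\xi -2\kappa \,k\xi -2a\,\dd u(q),\\
\dv q&=a\big( e'-|\nabla s|^2\big) -\beta \big( Q+\ip{k,H}+\ip{Z,\xi }\big) .
\end{split}
\]
Here
\[
e'-|\nabla s|^2=n-b-\beta ^2+\tr k-(b+\beta ^2)\ip{k\xi ,\xi }-2\beta \ip{q,\nabla \tau }-|q|^2 ,
\]
and $a(n-b-\beta ^2)=\beta Q$. Thus (\ref{sizes}) and (\ref{D}) yield $|Z|+|\dv q|\leq CD$. We also have $|\nabla k|\leq C\cB $, and lemma \ref{lem_S} shows
\begin{equation}
\label{W0}
\big| W_0-\tfrac{1}{2}V\nabla \tr k\big| \leq CV\Big( \frac{\cB }{\sqrt{n}}+D\Big) .
\end{equation}
In particular, $|2a\ip{q,W_0}|\leq CVD(\cB +D)$. Since $q$ is a gradient,
\[
\dv \big( \nabla _qq-(\dv q)q\big) =|\nabla q|^2+\cE (q,q)-|q|^2-(\dv q)^2 .
\]
For large $n$ we have $S\geq \frac{3}{4}Vg_0$. Hence proposition \ref{identity} leads to
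\[
v^{-2}\dv W_1\geq \ip{\cE ,G_1}+\tfrac{3}{4}\cB ^2-CD(\cB +D),
\]
where $G_1:=V^{-1}u^*S+q\otimes q$. This tensor is non--negative, and $|G_1-g|\leq C(D+n^{-1/2})$. From (\ref{hyp}) and $|P|\leq L\sqrt{n}$ we conclude
\[
\ip{\cE ,G_1}\geq \ip{P,G_1}\geq |P|\Big( \frac{c}{2\sqrt{n}}-CD\Big) \geq -|P|\frac{C^2\sqrt{n}}{2c}D^2\geq -\frac{C^2Ln}{2c}D^2 .
\]
This proves the first claim.

For the second claim write $v^{-2}W_2=\frac{1}{2}\nabla e+a(e-n)\nabla s$, where
\[
e=n+\tr k+|q|^2+2\beta \ip{q,\nabla \tau }+(\beta ^2-b)|\nabla \tau |^2 .
\]
We have $a|e-n|\leq C$. Since $\nabla ^2\tau =\ip{\xi ,B}+u^*H$, the gradient of the last two terms of $e$ is at most $C\delta (\cB +1)$. Now use (\ref{W0}) and $\nabla _qq=\frac{1}{2}\nabla |q|^2$.
\end{proof}

\begin{lem}
\label{middle}
Almost everywhere on $\{ D\leq D_*\} $ we have
\[
v^{-2}\dv W_2\geq \tfrac{1}{2}\cB ^2-C_*\sqrt{n},\qquad v^{-2}\dv W_3\geq \tfrac{n}{2}\psi ^2-\tfrac{1}{16}\cB ^2 .
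\]
\end{lem}
\begin{proof}
On this set $|k|+|G-g|+|u^*g'-g|\leq C_*$. Hence $e$, $e'$, $|u^*g'|^2$ and $\ip{\cK A,A}=n+2\tr k+\ip{\cK k,k}$ all differ from $n$ by at most $C_*\sqrt{n}$. In particular, $e\geq \frac{3}{4}n$.

The cone is conformal to $\dd s^2+g'$. Together with (\ref{gprime}) this gives
\[
\begin{split}
\nabla \dd U=\Big( \nabla q+\beta \ip{\xi ,B}+\beta u^*H,\ &B-\frac{2\kappa }{Q}(u^*H)\xi \Big) \\
&+a\big( \dd s\otimes \dd U+\dd U\otimes \dd s-G\,\partial _s\big) .
\end{split}
\]
Because $a\sqrt{n}\leq 1$, the second line has norm at most $C_*$ for $\dd s^2+g'$. Thus
\begin{equation}
\label{hess}
v^{-1}|\nabla \dd U|\geq (\sqrt{1-b}-\beta )\cB -C_*\geq \tfrac{3}{4}\cB -C_* .
\end{equation}
Moreover, (\ref{hyp}) yields
\[
\ip{\Ric ,G}\geq -e+\tr P-|P||G-g|\geq -n-C_*\sqrt{n}.
\]
By (\ref{convex}) and (\ref{ES}), $v^{-2}\dv W_2$ is at least
\[
v^{-2}|\nabla \dd U|^2+\big( \ip{\Ric ,G}+\ip{\cK A,A}\big) +a^2\big( e'^2-|u^*g'|^2-ne\big) .
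\]
Each of the last two summands is at least $-C_*\sqrt{n}$, and the first claim follows.

Equation (\ref{convex}) also gives $v^{-2}\dv W_3=e\psi ^2+2a^{-1}\psi \psi '\ip{\nabla D,\nabla s}$. We have $0\leq \psi '\leq \frac{\delta }{16(D+\delta )}$ and $a^{-1}\leq \sqrt{n}/\delta $. By (\ref{D}), the absolute value of the last term is at most $\frac{1}{4}\sqrt{n}\,\psi \cB \leq \frac{n}{4}\psi ^2+\frac{1}{16}\cB ^2$.
\end{proof}

Let $\chi :=\min \{ 1,(2-D)_+\} $ and define the locally Lipschitz vector field
\[
W:=\chi W_1+(1-\chi )W_2+W_3 .
\]
Set $\ell :=L+3-a^2n\geq L+2$ and $F:=|\dd U|^2+\ell a^{-2}v^2$. Then $W=\frac{1}{2}\nabla F$ on $\{ D\geq D_*\} $. Since $\Ric \geq -(L+1)g$, equations (\ref{convex}) and (\ref{ES}) show that everywhere
\begin{equation}
\label{far}
N:=\tfrac{1}{2}\Delta F=\tfrac{1}{2}\Delta |\dd U|^2+\ell |\dd U|^2\geq |\nabla \dd U|^2+|\dd U|^2 .
\end{equation}

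\begin{prop}
\label{positive}
There are an absolute constant $\delta $ and constants $c(L)$, $n_0(L)$ such that the following holds for $n\geq n_0$ and every harmonic $U$. Almost everywhere $\dv W\geq 0$, and
\[
\dv W\geq \tfrac{1}{4}v^2\big( \cB ^2+n\psi (D)^2\big) \qquad \text{on }\{ D\leq D_*\} .
\]
\end{prop}
\begin{proof}
On $\{ D>D_*\} $ use (\ref{far}). The term $\ip{\nabla \chi ,W_1-W_2}$ is supported in $\{ 1\leq D\leq 2\} $. By lemma \ref{near} and (\ref{D}) we can fix $\delta $ so small that, for large $n$, it is at least $-v^2(\frac{1}{8}\cB ^2+C)$ there. Lemmas \ref{near} and \ref{middle} now give on $\{ D\leq D_*\} $
\[
v^{-2}\dv W\geq \tfrac{1}{4}\cB ^2+\frac{n}{2}\psi ^2-\Big( \frac{CLn}{c}+C_*\sqrt{n}\Big) \min \{ D,2\} ^2 .
\]
By concavity, $\psi (D)\geq \frac{1}{2}\psi (2)\min \{ D,2\} $, and $\psi (2)$ is a positive absolute constant. Choose first $c$ and then $n_0$ so large that the bracket is at most $\frac{n}{16}\psi (2)^2$.
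\end{proof}

These are the constants of theorem \ref{main}. For the rest of the paper $(M,g)$ satisfies all of its assumptions. We extend $r$ by the constant $R_0$ to $M-E$. Fix a smooth non--increasing function $\phi $ with $\phi =1$ on $(-\infty ,0]$ and $\phi =0$ on $[1,\infty )$. For $R>R_0$ set $\phi _R:=\phi (r-R)$, and define the flux of a vector field $\Xi $ by
\[
\cF _R(\Xi ):=-\int \ip{\Xi ,\nabla \phi _R}.
\]
We now construct the harmonic map. It may run into the vertex of the cone, so at first it is only defined on a part of $M$.

\begin{prop}
\label{exist}
There are a connected open set $M_0\subset M$ which contains $\{ r\geq R\} $ for large $R$, and a harmonic map $U=(v,u):M_0\to \cC $, with the following properties.
\begin{enumerate}
\item[(i)] $v$ extends continuously to $\overline{M_0}$ and vanishes on $\partial M_0$.
\item[(ii)] For large $r$ write $u(x)=\exp _x\zeta (x)$ and $v(x)=e^{\kappa t(x)+\sigma (x)}$. Then $\zeta ,\sigma \to 0$ in $C^1$ as $r\to \infty $. Moreover, $e^r\omega ^2$ is integrable on $\{ r\geq R\} $ for large $R$, where
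\[
\omega :=\sum _{i=0}^2\Big( |(\nabla ^0)^i(g-g_0)|+|(\nabla ^0)^i\zeta |+|(\nabla ^0)^i\sigma |\Big) .
\]
\item[(iii)] For all large $R$ we have the integrated inequality
\[
\int _{M_0}\phi _R\dv W\leq \cF _R(W).
\]
\end{enumerate}
\end{prop}
\begin{proof}
We use two facts on maps into a complete simply connected manifold of non--positive curvature. Smooth boundary values on a compact manifold extend to a smooth harmonic map, which minimizes the energy (cf.~\cite{Ham}). If $d$ is the distance between a harmonic map and a smooth map whose tension field has norm $\vartheta $, then $\Delta d\geq -\vartheta $ weakly (cf.~\cite{ScYa}).

\emph{Step 1: approximate solutions.} For $\varepsilon >0$ let $\cC _\varepsilon $ be $\R \times X$ with the metric $a^{-2}\dd v^2+(v^2+\varepsilon ^2)g'$. It is complete and has non--positive curvature, because the warping function is convex. Let $U_0=(v_0,u_0)$, where $v_0:=(1-\phi _{R_0+1})e^{\kappa t}$ and $u_0:M\to X$ is a smooth map with $u_0=o$ for $r\leq R_0+2$ and $u_0=\mathrm{id}$ for $r\geq R_0+3$.

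The tension field of $U_0:M\to \cC _\varepsilon $ is supported in $E$. As $\varepsilon \to 0$, its norm converges locally uniformly to a function in $O(e^{-(Q-1-\kappa )r})$, since the model map is harmonic for $g_0$.

Exhaust $M$ by compact smooth domains $\Omega _j$, and solve the Dirichlet problem for harmonic maps $\Omega _j\to \cC _\varepsilon $ with boundary values $U_0$. For fixed $j$, the minimal value $m(\varepsilon )$ of $\int |\dd U|^2$ is non--decreasing in $\varepsilon $, and the minimizer satisfies
\[
\tfrac{3}{4}\varepsilon ^2\int _{\Omega _j}e'\leq m(\varepsilon )-m(\varepsilon /2)\longrightarrow 0\qquad (\varepsilon \to 0).
\]
Hence we can choose $\varepsilon _j\to 0$ such that the solutions $U_j=(v_j,u_j)$ satisfy $\varepsilon _j^2\int _{\Omega _j}e_j'\to 0$, and such that the norm $\vartheta _j$ of the tension field of $U_0$ is at most $C'e^{-(Q-2)r}$ on $\Omega _j$. Here and below $C'$ does not depend on $j$.

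\emph{Step 2: estimates on the end.} Let $d_j$ be the distance between $U_j$ and $U_0$, extended by zero outside $\Omega _j$. We have $\dv _g\xi \to Q$ and $|\xi |_g\to 1$ as $r\to \infty $, and $Q\geq 15$. Integrating $\dv (\varphi ^2\xi )$ therefore gives, for some $R_1$,
\begin{equation}
\label{gap}
4\int \varphi ^2\leq \int |\nabla \varphi |^2\qquad \text{if $\varphi $ has compact support in $\{ r\geq R_1\} $ and $\varphi |_{r=R_1}=0$.}
\end{equation}
It follows that $\int _E\varphi ^2\leq C'\int _E|\nabla \varphi |^2$ for all $\varphi $ with compact support in $M$. Indeed, otherwise there is a sequence of norm one in $L^2(E)$ whose gradients tend to zero. A subsequence converges locally to a constant, which is zero because $E$ has infinite volume. After a cut off this contradicts (\ref{gap}).

Testing $\Delta d_j\geq -\vartheta _j$ with $d_j$ now shows that $d_j$ is bounded in $L^2(E)$. Testing with $w^2d_j$, where $w:=(1-\phi _{R_1})e^r$, gives
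\[
4\int w^2d_j^2\leq \int |\nabla (wd_j)|^2\leq \int |\nabla w|^2d_j^2+\int w^2\vartheta _jd_j .
\]
Outside a compact subset of $E$ we have $|\nabla w|^2\leq 2w^2$, and $w\vartheta _j$ is bounded in $L^2(\Omega _j)$. Together with the local maximum estimate for subsolutions (cf.~\cite[Thm.~8.17]{GilTr}) this yields
\begin{equation}
\label{dj}
\int _Ee^{2r}d_j^2\leq C',\qquad d_j\leq C'e^{-r}.
\end{equation}
The second inequality holds on any given compact subset of $\{ r\geq R_1+1\} $ once $j$ is large, with $C'$ independent of this subset.

\emph{Step 3: the limit.} In $\cC _{\varepsilon _j}$, equation (\ref{convex}) reads $\frac{1}{2}\Delta v_j^2=a^2(|\dd U_j|^2-\varepsilon _j^2e_j')$. For fixed $R$ and large $j$, the function $v_j$ vanishes on $\partial \Omega _j\cap \mathrm{supp}\,\phi _R$. Thus
\begin{equation}
\label{energy}
\int _{\Omega _j}\phi _R|\dd U_j|^2=\frac{1}{2a^2}\int v_j^2\Delta \phi _R+o(1)\qquad (j\to \infty ).
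\end{equation}
For large $R$ this is bounded in $j$, since $|v_j-v_0|\leq ad_j$. The Bochner formula gives
\begin{equation}
\label{Nj}
N_j:=\tfrac{1}{2}\Delta |\dd U_j|^2+\ell |\dd U_j|^2\geq |\nabla \dd U_j|^2+|\dd U_j|^2 ,
\end{equation}
so $|\dd U_j|$ is locally uniformly bounded on $M$. A subsequence of $v_j$ converges locally uniformly to a function $v$.

Since $v_0\geq e^{-\kappa r}$ for large $r$, (\ref{dj}) shows that there
\begin{equation}
\label{close}
|\log (v_j/v_0)|+\mathrm{dist}(u_j,\mathrm{id})\leq C'e^{\kappa r}d_j .
\end{equation}
Let $M_0$ be the component of $\{ v>0\} $ which contains all points with large $r$. On compact subsets of $M_0$ the maps $u_j$ are uniformly Lipschitz for large $j$, and by (\ref{close}) they are bounded. By elliptic regularity a subsequence of $U_j$ converges smoothly on $M_0$ to a harmonic map $U:M_0\to \cC $. Property (i) is clear.

To prove (ii), consider the unit ball about a point $x$ with large $r$. Move $x$ to $o$, in domain and target, by an isometry of $X$ which preserves $\xi $, and divide $v$ by $v_0(x)$. This is a homothety of $\cC $, and it leaves the model map unchanged. Now $U$ has values in a fixed compact subset of $\cC $. On smaller balls its energy is bounded by (\ref{convex}), and hence its gradient is bounded by (\ref{far}).

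Subtract the equation of the model map from the equation of $U$. In fixed coordinates the difference $y$ of the two maps satisfies
\[
|\Delta _gy|\leq C'\big( |y|+|\partial y|+e^{-(Q-1)r(x)}\big) .
\]
Interior estimates (cf.~\cite[Thm.~9.11]{GilTr}) give, for any fixed $p>n$,
\[
\| y\| _{W^{2,p}(B_{1/2})}\leq C'\big( \| y\| _{L^2(B_1)}+e^{-(Q-1)r(x)}\big) .
\]
By (\ref{dj}) and (\ref{close}), $e^{(1-\kappa )r}(|\zeta |+|\sigma |)$ is bounded and square integrable for large $r$. Sobolev's inequality and summation over a covering of bounded multiplicity prove (ii).

\emph{Step 4: the integrated inequality.} Fix a large $R$. Since $M$ is complete, there are compactly supported cut off functions $\eta _\epsilon $ with $|\nabla \eta _\epsilon |\leq \epsilon $ which equal $1$ on $\mathrm{supp}\,\nabla \phi _R$, and on any given compact set for small $\epsilon $. By (\ref{Nj}),
\[
\big| \ip{\eta _\epsilon \nabla \eta _\epsilon ,\nabla |\dd U_j|^2}\big| \leq \epsilon \big( \eta _\epsilon ^2N_j+|\dd U_j|^2\big) .
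\]
Integration by parts and (\ref{energy}) therefore give
\[
(1-\epsilon )\int \phi _R\eta _\epsilon ^2N_j\leq \frac{1}{2}\int \big( |\dd U_j|^2+\ell a^{-2}v_j^2\big) \Delta \phi _R+C'\epsilon +o(1).
\]
As $N_j\geq 0$, we may discard $M-M_0$ and apply Fatou's lemma, first for $j\to \infty $ and then for $\epsilon \to 0$. We obtain
\begin{equation}
\label{intN}
\int _{M_0}\phi _RN\leq \cF _R(\tfrac{1}{2}\nabla F)<\infty .
\end{equation}

The field $W':=W-\frac{1}{2}\nabla F$ vanishes on $\{ D\geq D_*\} $. On $\{ D\leq D_*\} $ we have $|W'|\leq C'v^2(1+\cB )\leq C'N$, by lemma \ref{near}, (\ref{hess}), (\ref{far}) and $e\geq \frac{3}{4}n$. So $\phi _RW'$ is integrable on $M_0$.

Put $\gamma _\epsilon :=\eta _\epsilon \min \{ 1,(v/\epsilon -1)_+\} $. By (i) this function has compact support in $M_0$, and on any compact subset of $M_0$ it equals $1$ for small $\epsilon $. On $\{ D\leq D_*\} $ its gradient is bounded independently of $\epsilon $, because $|\nabla \log v|=a|\nabla s|$ is bounded there. We have
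\[
\int _{M_0}\phi _R\gamma _\epsilon \dv W=\int _{M_0}\phi _R\gamma _\epsilon N-\int _{M_0}\ip{W',\nabla (\phi _R\gamma _\epsilon )}.
\]
Let $\epsilon \to 0$. On the left we use $\dv W\geq 0$ and Fatou's lemma. On the right we use (\ref{intN}) and dominated convergence. This proves (iii).
\end{proof}

\section{Proof of the main theorem}
Let $U$ be the map of proposition \ref{exist}. We claim that
\begin{equation}
\label{flux}
\lim _{R\to \infty }\cF _R(W)=0 .
\end{equation}
In this section \emph{integrable} means integrable on $\{ r\geq R\} $ for large $R$. The flux of an integrable vector field tends to zero. By (ii), $D\to 0$ as $r\to \infty $ and $D+\cB +|f|\in O(\omega )$. Hence $W=W_1+W_3$ for large $r$, and $W-W_0\in O(V\omega ^2)$. Since $V\leq e^r$, this difference is integrable. It remains to treat $W_0$, which is only of first order in $\omega $. We compare it with the divergence free tensor
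\[
T:=\cE -\tfrac{1}{2}(\tr \cE )g .
\]
For every vector field $\Xi $,
\begin{equation}
\label{bianchi}
\dv (T\Xi )=-\ip{\cE ,\tfrac{1}{2}(\dv \Xi )g-\nabla \Xi }.
\end{equation}

First we show that $TY$ is integrable. Since $\cE -P\geq 0$ and $n\geq c^2$, assumption (\ref{hyp}) implies
\[
\tr \cE \geq \frac{c}{\sqrt{n}}|P|+|\cE -P|\geq \frac{c}{\sqrt{n}}|\cE | .
\]
Take $\Xi =\varphi \xi $ with $\varphi :=e^r/(1+\epsilon e^{3r})$, so that $|\nabla ^0\log \varphi |\leq 2$. There is an $R_2$, independent of $\epsilon >0$, such that $\dv \Xi \geq (Q-3)\varphi $ and $|\nabla \Xi |\leq 4\varphi $ for $r\geq R_2$. Because $Q-3\geq \sqrt{n}/3$ and $c\geq 30$, equation (\ref{bianchi}) gives
\[
-\dv (T\Xi )\geq \varphi |\cE |\qquad \text{for }r\geq R_2 .
\]
For fixed $\epsilon $, the field $T\Xi \in O(e^{-(Q+1)r})$ is integrable. Thus $\int _{r\geq R_2}\varphi |\cE |$ is bounded by the boundary term on $\{ r=R_2\} $, uniformly in $\epsilon $. Letting $\epsilon \to 0$ shows that $e^r|\cE |$ is integrable. Hence so is $TY$, and $\cF _R(TY)\to 0$.

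Next we show $\cF _R(W_0+TY)\to 0$. For large $R$ define a metric and a map on all of $X$ by
\[
\tilde{g}:=g_0+(1-\phi _{R-1})(g-g_0),\qquad \tilde{u}(x):=\exp _x\big( (1-\phi _{R-1})\zeta (x)\big) .
\]
They agree with $(g,u)$ for $r\geq R$ and with $(g_0,\mathrm{id})$ for $r\leq R-1$. Let $\tilde{W}_0$, $\tilde{\cE }$, $\tilde{T}$ be the corresponding objects. Then $\tilde{\cE }\in O(\omega )$ and $\tilde{u}^*S-S\in O(V\omega )$, uniformly in $R$. Proposition \ref{identity} applies to $(\tilde{g},\tilde{u})$, since it needs neither harmonicity nor a curvature assumption. Together with (\ref{bianchi}) and the definition of $S$ it gives
\[
\dv _{\tilde{g}}\tilde{W}_0=\langle \tilde{\cE },S\rangle +O(V\omega ^2),\qquad \dv _{\tilde{g}}(\tilde{T}Y)=-\langle \tilde{\cE },S\rangle +O(V\omega ^2).
\]
Both fields vanish for $r\leq R-1$. The divergence theorem on $X$ and (ii) now yield
\[
|\cF _R(W_0+TY)|=\Big| \int _{(X,\tilde{g})}\phi _R\dv _{\tilde{g}}(\tilde{W}_0+\tilde{T}Y)\Big| \leq C'\int _{r\geq R-1}e^r\omega ^2\longrightarrow 0 .
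\]
This proves (\ref{flux}).

By (iii) and proposition \ref{positive}, we conclude that $\dv W=0$ almost everywhere on $M_0$. Hence the open set $\{ 0<D<D_*\} $ is empty. The function $D$ is continuous on the connected set $M_0$ and tends to zero as $r\to \infty $, so it vanishes identically. This means that $u:M_0\to (X,g_0)$ is a local isometry and that $q=0$.

In particular, $|\nabla \log v|=\kappa $ on $M_0$. Thus $v$ cannot tend to zero along a path of finite length in $M_0$, and (i) shows that $M_0=M$. A local isometry from a complete manifold is a covering. Since $X$ is simply connected, $u$ is an isometry from $(M,g)$ onto $X$.\qed

\end{document}
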